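# Complete transfer of energy to high frequencies for irrotational water waves with surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the deep-water gravity–capillary system, in two and three space dimensions, that move all but an arbitrarily small fraction of their energy from arbitrarily long waves to arbitrarily short waves. The energy can be prescribed. Hence data that are arbitrarily small in any Sobolev norm can become arbitrarily large in any Sobolev norm above the energy, and generic data do not have global bounded solutions. This contrasts with the theorem of Ifrim, Pineau and Tataru for pure gravity waves. We also obtain complete energy transfer on the fixed torus $\mathbb T^2$, with or without gravity, and deduce ill-posedness there up to half a derivative above scaling.

## 1. Introduction

We consider irrotational water waves in infinite depth, with surface tension $1$ and gravity $g\ge0$:

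$$
\begin{aligned}
\partial_t\eta&=G(\eta)\psi,\\
\partial_t\psi&=-g\eta+\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\end{aligned}
\tag{1.1}
$$

Here $G(\eta)$ is the Dirichlet–Neumann operator, and $x$ lies in $\mathbb R^d$, $d\in\{1,2\}$, or in $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$. The potential $\psi$ is defined modulo functions of $t$, and on a torus $\eta$ has mean zero. On $\mathbb R^d$, any positive values of gravity and surface tension reduce to $g=1$ by scaling. Set

$$
u=(g+|D|^2)^{1/2}\eta+i|D|^{1/2}\psi,\qquad \omega(\xi)=(g|\xi|+|\xi|^3)^{1/2},\qquad \Omega=\omega(D).
$$

We write $\|\cdot\|$ for the $L^2$ norm. The quadratic part of the energy is $\frac12\|u\|^2$, and the linearized equation is $u_t=-i\Omega u$.

A *solution* is a function $u\in L^\infty_tH^r\cap C_tL^2$, with $r>(d+3)/2$, for which (1.1) holds in distributions. This is the range of regularity of the Cauchy theory of Alazard, Burq and Zuily [2].

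### Previous results

Nguyen [20] asked at what regularity the nonlinear water wave systems obey the Strichartz estimates of their linearizations. Locally in time, he proved the optimal estimates for gravity waves and the semiclassical estimates for gravity–capillary waves. Estimates of this kind lower the threshold of the Cauchy theory [1, 10]. They require no spatial decay of the data. The global form of the question is therefore whether small waves in unweighted Sobolev spaces obey the linear bounds for all time.

For three-dimensional *pure gravity* waves, Zheng [25] proved almost global existence for such data. Ifrim, Pineau and Tataru [16] then proved global well-posedness, with uniform energy and Strichartz-type bounds, assuming only smallness in a critical Besov space.

Earlier global results require localized data. In three dimensions they are due to Germain, Masmoudi and Shatah [13] and Wu [22], and, for the gravity–capillary system, to Deng, Ionescu, Pausader and Pusateri [8]. For periodic waves with surface tension, long but finite lifespans are known; see for example [5, 11].

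In the opposite direction, wave turbulence theory predicts a cascade of energy to short capillary waves [24]. Rigorous growth of Sobolev norms is known for semilinear models [6, 12, 14]. For water waves, the results we know use vorticity. Hu, Luo and Yao [15] proved growth of the vorticity gradient. Langella, Maspero, Murgante and Terracina [17] proved arbitrarily large growth of high Sobolev norms for periodic gravity waves with constant vorticity $\gamma$, where $\gamma^2/g\in\mathbb Q\setminus\{0\}$. In their solutions a lower Sobolev norm, still above the energy, remains small.

To our knowledge, arbitrarily large growth was not known for small-amplitude irrotational waves. Nor was transfer of the bulk of the energy known for any water wave system.

### Results

Let $P_{\le\Lambda}$ and $P_{\ge\Lambda}$ be sharp Fourier projections. Normalize the Fourier transform by $f(x)=\int e^{ix\cdot\xi}\hat f(\xi)\,d\xi$, with a sum on tori, and put

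$$
\|f\|_A=\int|\hat f|\,d\xi,\qquad \|f\|_{A'}=\int\langle\xi\rangle^{3/2}|\hat f|\,d\xi .
$$

For $g=1$, the norm $\|u\|_{A'}$ controls $\eta,\nabla\eta,\nabla^2\eta$ and $\nabla\psi$ pointwise. All solutions constructed below can be taken in $C([0,T];H^s)$ for any prescribed $s$.

**Theorem 1 (complete energy transfer).** *Let $d\in\{1,2\}$, $g=1$ and $0<\varepsilon<1$. There is $C_\varepsilon$ such that for every $\Lambda\ge C_\varepsilon$ and every $E>0$ there are $T>0$ and a solution on $[0,T]\times\mathbb R^d$ with the following properties.*

- *(a) $\hat u(0)$ is smooth and supported in $\{(C_\varepsilon\Lambda)^{-1}\le|\xi|\le C_\varepsilon\}$, and $\|u(0)\|=E$.*
- *(b) $\|P_{\ge1/\Lambda}u(0)\|\le\varepsilon E$ and $\|P_{\le\Lambda}u(T)\|\le\varepsilon E$.*
- *(c) $\big|\|u(t)\|-E\big|\le\varepsilon E$ and $\|u(t)\|_{A'}\le\varepsilon$ for all $t\in[0,T]$.*

Fixing a small $\varepsilon$, taking $E=\Lambda^{-r/2}$ and letting $\Lambda\to\infty$ gives the next statement.

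**Corollary 2 (instability of still water).** *Let $d\in\{1,2\}$ and $g=1$. For all $s,r,K>0$ there is a solution on $\mathbb R^d$ with Schwartz data such that*

$$
\|u(0)\|_{H^s}<1/K,\qquad \|u(T)\|_{H^r}>K .
$$

By conservation of energy, the range $r>0$ is optimal for waves of small slope. Thus the simplest linear estimate, the $L^\infty_tH^r$ bound, fails globally in time even with an arbitrary loss of derivatives. The uniform bounds of [16] have no analogue for any positive surface tension.

**Theorem 3 (generic unboundedness).** *Let $d\in\{1,2\}$, $g=1$ and $(d+3)/2<r\le s\le\infty$, with $r$ finite. For each $M$, the set of $u_0\in H^s(\mathbb R^d)$ that have a solution on $[0,\infty)$ with $\sup_t\|u(t)\|_{H^r}\le M$ is closed and nowhere dense. Hence, for a dense $G_\delta$ set of data in $H^s$, the solution either breaks down in finite time or is unbounded in $H^r$.*

**Theorem 4 (the fixed torus).** *Consider (1.1) on $\mathbb T^2$, with any fixed $g\ge0$.*

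- *(i) For every $\varepsilon>0$ there are $N\ge1$ and a nonzero solution such that $\hat u(0)$ is supported in $|\xi|\le N$,*
$$
\|P_{\le N/\varepsilon}u(T)\|\le\varepsilon\|u(0)\|,\qquad \big|\|u(T)\|-\|u(0)\|\big|\le\varepsilon\|u(0)\|,
$$
*and $\eta,\nabla\eta,\nabla^2\eta,\nabla\psi$ are bounded by $\varepsilon$ on $[0,T]\times\mathbb T^2$. In particular, for each $r>0$ the ratio $\|u(T)\|_{H^r}/\|u(0)\|_{H^r}$ can be arbitrarily large.*
- *(ii) If $1<r<3/2$, then for every $K$ there is a solution with $T<1/K$, $\|u(0)\|_{H^r}<1/K$ and $\|u(T)\|_{H^r}>K$.*

The scaling exponent for capillary waves with $d=2$ is $r=1$, so (ii) is ill-posedness above scaling.

We do not decide which alternative in Theorem 3 occurs, and we give no bound on $T$ in Theorem 1. For $r\ge3/2$, the data in Theorem 4 are not small in $H^r$.

### Method

A wave climbs a long chain of resonant triads, absorbing one long wave at each step. The main new ingredient is an asymptotically sharp virial inequality for such chains (Section 3). It shows that, for suitable data, the long waves are almost completely exhausted at one and the same time.

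On $\mathbb R^d$ the triads are collinear. They can therefore be realized by thin wave packets of vanishing energy. To pass to exact solutions, we use that all multilinear terms of the Hamiltonian have bounded symbols in the variable $u$ (Section 2).

Three-wave resonances of water waves are classical [19], and the three-wave approximation was justified for one triad in finite depth in [21]. Nearly collinear triads of one gravity wave and two capillary waves are seen in experiments [3]. The collinear resonances also appear in the study of the kinetic equation in [9]. Shadowing an orbit of a finite resonant system is the strategy of [6]. Baire arguments for unbounded orbits appear in [12, 14].

## 2. Stability of approximate solutions

In this section the domain is either $\mathbb R^d$ with $g=1$, or $\mathbb T_L^2=\mathbb R^2/(2\pi L\mathbb Z)^2$ with $L\ge1$ and $0\le g\le1$. On the torus, functions have mean zero and Lebesgue measure is not normalized. All constants are independent of $L$ and $g$, including the one in

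$$
\|f\|_{A'}\le C\|f\|_{H^3}.
$$

Gradients refer to the real inner product $(f,h)=\operatorname{Re}\int f\bar h$. We write $u^+=u$ and $u^-=\bar u$.

System (1.1) is $\eta_t=\delta H/\delta\psi$, $\psi_t=-\delta H/\delta\eta$ (see [23, 7, 18]), where

$$
H=\frac12\int\psi\,G(\eta)\psi+\frac g2\int\eta^2+\int\big(\sqrt{1+|\nabla\eta|^2}-1\big).
$$

In terms of $u$, it reads $u_t=-i\Omega\nabla H(u)$.

**Lemma 5.** *There are $c_0,C>0$ such that, for $u\in L^2$ with $\|u\|_A\le c_0$,*

$$
\nabla H(u)=u+F(u),\qquad F(u)=\sum_{n\ge2}F_n(u,\dots,u).
$$

*The maps $F_n$ are symmetric and real multilinear, and*

$$
\widehat{F_n(u_1,\dots,u_n)}(\xi)=\sum_{\iota\in\{\pm\}^n}\int_{\xi_1+\dots+\xi_n=\xi}\mu_n^\iota(\xi_1,\dots,\xi_n)\prod_l\widehat{u_l^{\iota_l}}(\xi_l),
\qquad|\mu^\iota_n|\le C^n. \tag{2.1}
$$

*Proof.* Put $\zeta=e^{z|D|}\eta$ for $z<0$, and flatten the fluid domain by $(x,z)\mapsto(x,z+\zeta)$. Then $\int\psi G(\eta)\psi$ is the minimum of

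$$
\int_{z<0}(I+\mathsf E)\nabla\phi\cdot\nabla\phi
$$

over $\phi$ with trace $\psi$. The symmetric matrix $\mathsf E$ is an analytic function of $\nabla_{x,z}\zeta$ vanishing at $0$, and $\|\nabla_{x,z}\zeta\|_{L^\infty}\lesssim\|u\|_A$.

Let $\mathsf v_0=\nabla_{x,z}e^{z|D|}\psi$. Let $\Pi$ be the orthogonal projection onto the $L^2$ closure of the gradients of test functions in $\{z<0\}$. The minimizing gradient $\mathsf v$ satisfies $\mathsf v=\mathsf v_0-\Pi\mathsf E\mathsf v$. Therefore

$$
\int\psi G(\eta)\psi=((I+\mathsf E)\mathsf v,\mathsf v_0)=\|\mathsf v_0\|^2+\sum_{k\ge0}\big(\mathsf E(-\Pi\mathsf E)^k\mathsf v_0,\mathsf v_0\big).
$$

Expand $\mathsf E$ in powers of $\nabla_{x,z}\zeta$ and take the horizontal Fourier transform. On $L^2(\{z<0\},dz)$:

- $\Pi$ acts at each frequency as an orthogonal projection, since it commutes with horizontal translations;
- a component of $\nabla_{x,z}\zeta$ at frequency $\xi$ is a multiplication operator of norm at most $|\xi||\hat\eta(\xi)|$;
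- $\hat{\mathsf v}_0(\xi)$ has norm $|\xi|^{1/2}|\hat\psi(\xi)|$.

So the term of degree $n$ is a multilinear form in $|D|\eta$ and $|D|^{1/2}\psi$ with symbol bounded by $C^n$. The same holds for the surface energy, by the binomial series. Both $|D|\eta$ and $|D|^{1/2}\psi$ are bounded Fourier multipliers applied to $u^\pm$. Symmetrizing and differentiating gives (2.1). The series converge by Young's inequality. ∎

Being a Hessian, $F'(u)$ is symmetric. After decreasing $c_0$, Young's inequality gives, for $\|u\|_A\le c_0$ and $r\ge0$,

$$
\begin{gathered}
\|F'(u)v\|\le\tfrac12\|v\|,\qquad \|F''(u)[v,w]\|\le C\|v\|\|w\|_A,\qquad \|F(u)\|_{A'}\le C\|u\|_{A'},\\
\|F(u)\|_{H^r}\le C_r\|u\|_{H^r},\qquad H(u)=\tfrac12\|u\|^2\big(1+O(\|u\|_A)\big).
\end{gathered}\tag{2.2}
$$

Define the residual $\operatorname{Res}U=\partial_tU+i\Omega(U+F(U))$.

**Lemma 6.** *Let $U_1,U_2\in L^\infty([0,T];H^{3/2})$ satisfy $\|U_i\|_A\le c_0$, $\partial_tU_i\in L^\infty L^2$ and $\|\partial_tU_i\|_A\le\nu$. Then*

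$$
\sup_t\|U_1-U_2\|\le Ce^{C\nu T}\Big(\|U_1(0)-U_2(0)\|+\int_0^T\|\operatorname{Res}U_1-\operatorname{Res}U_2\|\,dt\Big).
$$

*Proof.* Let $v=U_1-U_2$ and $\mathcal L=I+\int_0^1F'(U_2+\theta v)\,d\theta$. The operator $\mathcal L$ is symmetric, with $\frac12\le\mathcal L\le\frac32$ and $\|\partial_t\mathcal L\|\le C\nu$. Also $\mathcal Lv=v+F(U_1)-F(U_2)\in H^{3/2}$, and

$$
v_t=-i\Omega\mathcal Lv+\operatorname{Res}U_1-\operatorname{Res}U_2 .
$$

Since $(\mathcal Lv,i\Omega\mathcal Lv)=0$, Gronwall's inequality for $(\mathcal Lv,v)$ gives the claim. ∎

The next proof differentiates in time, as is usual in the presence of surface tension (see [18]).

**Proposition 7.** *Let $s=3j/2$ with $j\ge4$ an integer. There are $\nu_s,C>0$ with the following property. Let $u_0\in H^s$ and $U\in L^\infty([0,T];H^s)$ with $\partial_tU\in L^\infty L^2$. Suppose that, on $[0,T]$,*

$$
\|U\|_{A'}+\|\partial_tU\|_A\le\nu\le\nu_s,\qquad \|U\|_{H^s}+\|u_0\|_{H^s}\le B,
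$$

$$
\|u_0-U(0)\|+\int_0^T\|\operatorname{Res}U\|\,dt<\rho,\qquad Ce^{C\nu T}\rho^{1-3/s}B^{3/s}\le\nu. \tag{2.3}
$$

*Then there is a solution $u\in L^\infty([0,T];H^s)$ with $u(0)=u_0$. It conserves $H$, and*

$$
\|u\|_{A'}\le2\nu,\qquad\|u_t\|_A\le C\nu,\qquad\|u-U\|\le Ce^{C\nu T}\rho .
$$

*Proof.* **Energy estimate.** Let $u$ solve the ordinary differential equation

$$
u_t=-i\Omega(u+P_{\le R}F(u)),\qquad u(0)=P_{\le R}u_0 .
$$

It conserves $H$. The map $P_{\le R}F(P_{\le R}\,\cdot)$ satisfies (2.1) and has symmetric derivative; in this step we denote it by $F$. Assume that $\|u\|_A$ is small, depending on $j$.

Let $\tilde u(\xi)=|\hat u(\xi)|+|\hat u(-\xi)|$. For a tuple $(\xi_1,\dots,\xi_n)$, let $\lambda_1\ge\lambda_2$ be the two largest of the numbers $\langle\xi_l\rangle^{3/2}$. Write $f\prec_aW$ if

$$
|\hat f(\xi)|\le\sum_{n\ge a}C^n\int_{\xi_1+\dots+\xi_n=\xi}W\prod_l\tilde u(\xi_l),
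$$

with $C$ depending only on $j$. We use two rules.

1. If $f\prec_aW$, then $\Omega f\prec_a\lambda_1W$. This holds because $\omega(\xi)\le n^{3/2}\lambda_1$.
2. Suppose $f_i\prec_1\lambda_1^{j_i}$ for $1\le i\le k$, where $j_i\ge1$ and $\sum j_i=l\le j$. Then $F^{(k)}(u)[f_1,\dots,f_k]\prec_2\lambda_1^l$. If $k\ge2$, the weight improves to $\lambda_1^{l-1}\lambda_2$.

For the second rule, insert the series into (2.1). The $f_i$ involve disjoint groups of variables, so only one group contains the largest variable. The combinatorial factors are at most exponential in the total number of variables.

Put $w_l=\partial_t^lu$. Differentiating the equation gives, for $l\ge1$,

$$
w_{l+1}=-i\Omega\big((I+F'(u))w_l+\mathcal R_l\big).
$$

Here $\mathcal R_l$ is a linear combination of terms $F^{(k)}(u)[w_{j_1},\dots,w_{j_k}]$ with $k\ge2$, $j_i\ge1$ and $\sum j_i=l$. Induction yields

$$
w_j-(-i\Omega)^ju\prec_2\lambda_1^j,\qquad \Omega\mathcal R_j\prec_2\lambda_1^j\lambda_2 .
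$$

By Young's inequality,

$$
\|w_j-(-i\Omega)^ju\|\le C\|u\|_A\|u\|_{H^s},\qquad\|\Omega\mathcal R_j\|\le C\|u\|_{A'}\|u\|_{H^s}.
$$

Hence $\mathcal E=2H(u)+((I+F'(u))w_j,w_j)$ is comparable to $\|u\|_{H^s}^2$. Since $i\Omega$ is skew-symmetric and $\|u_t\|_A\le C\|u\|_{A'}$,

$$
\frac{d\mathcal E}{dt}=(F''(u)[w_j,u_t],w_j)-2\big((I+F'(u))w_j,i\Omega\mathcal R_j\big)\le C\|u\|_{A'}\mathcal E. \tag{2.4}
$$

**Continuation and limit.** Denote the truncated solution by $u_R$, and return to the original $F$. As long as $\|u_R\|_{A'}\le2\nu$, estimate (2.4) gives $\|u_R\|_{H^s}\le Ce^{C\nu T}B$. Therefore

$$
\operatorname{Res}u_R=i\Omega(1-P_{\le R})F(u_R)=O(R^{3/2-s})\quad\text{in }L^2 .
$$

For large $R$, Lemma 6 gives $\|u_R-U\|\le Ce^{C\nu T}\rho$. Interpolation and (2.3), with a large enough constant there, give

$$
\|u_R-U\|_{A'}\le C\|u_R-U\|^{1-3/s}\|u_R-U\|_{H^s}^{3/s}\le\nu/2 .
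$$

The same interpolation applies at $t=0$. By continuity, $u_R$ exists and satisfies these bounds on all of $[0,T]$. By Lemma 6, the family $u_R$ is Cauchy in $C([0,T];L^2)$ as $R\to\infty$. Its limit is the required solution. ∎

## 3. Resonant chains

A *resonant triad* is a triple $(k,p,q)$ of nonzero vectors with $q=k+p$ and $\omega(q)=\omega(k)+\omega(p)$. A *chain of length $n$* is a sequence of resonant triads

$$
(k_{j-1},p_j,k_j),\qquad 1\le j\le n .
$$

Its set of *carriers* is $\mathcal K=\{k_0,\dots,k_n,p_1,\dots,p_n\}$. The chain is *closed* if these $2n+1$ vectors are distinct and every resonant triad with at least two entries in $\mathcal K$ belongs to the chain, up to exchanging its first two entries.

The cubic part of $H$ is $\frac12\int\eta\,(|\nabla\psi|^2-(|D|\psi)^2)$; see [7]. In particular, the symbols $\mu_2^\iota(\xi,\xi')$ are continuous, jointly with $g$, wherever $\xi$, $\xi'$ and $\xi+\xi'$ are nonzero.

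Write $[\xi]=(g+|\xi|^2)^{1/2}$. If $u=\sum z_\kappa e^{i\kappa\cdot x}$, then

$$
\eta=\sum\frac{z_\kappa e^{i\kappa\cdot x}+\text{c.c.}}{2[\kappa]},\qquad\psi=\sum\frac{z_\kappa e^{i\kappa\cdot x}-\text{c.c.}}{2i|\kappa|^{1/2}} .
$$

For $k\ne p$ and $q=k+p$, the coefficient of $z_kz_p\bar z_q$ in the cubic energy density is therefore

$$
\gamma(k,p)=\frac18\left(\frac{|k||p|+k\cdot p}{[q]\sqrt{|k||p|}}-\frac{|q||p|-q\cdot p}{[k]\sqrt{|q||p|}}-\frac{|q||k|-q\cdot k}{[p]\sqrt{|q||k|}}\right). \tag{3.1}
$$

Put $\gamma_j=\gamma(k_{j-1},p_j)$. Keeping only the interactions along the chain gives the *resonant system*

$$
\begin{aligned}
\dot z_{k_j}&=-2i\omega(k_j)\big(\gamma_jz_{k_{j-1}}z_{p_j}+\gamma_{j+1}z_{k_{j+1}}\bar z_{p_{j+1}}\big),\\
\dot z_{p_j}&=-2i\omega(p_j)\gamma_jz_{k_j}\bar z_{k_{j-1}} .
\end{aligned}\tag{3.2}
$$

Amplitudes with indices out of range are zero. The system conserves $\sum|z_\kappa|^2$, so its solutions are global.

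Substitute $z_{k_j}=\omega(k_j)^{1/2}a_j$ and $z_{p_j}=i\omega(p_j)^{1/2}b_j$, with $a_j,b_j$ real. Then (3.2) becomes

$$
\dot a_j=V_jb_ja_{j-1}-V_{j+1}b_{j+1}a_{j+1},\qquad \dot b_j=-V_ja_{j-1}a_j, \tag{3.3}
$$

where $V_j=V(k_{j-1},p_j)$ and

$$
V(k,p)=2\gamma(k,p)\big(\omega(k)\omega(p)\omega(k+p)\big)^{1/2}.
$$

Call a sequence $(V_j)_{j\ge0}$ *admissible* if it is positive and nondecreasing, and its increments $\Delta_j=V_{j+1}-V_j$ satisfy $\Delta_j^2\le\Delta_{j-1}\Delta_{j+1}$ for $j\ge1$.

**Lemma 8 (simultaneous depletion).** *Let $(V_j)$ be admissible. Put $y_j=\sum_{i=1}^jV_i^{-1}$ and $Y=y_{n+1}$. Suppose $2\le m\le n$ and $y_m\le Y/m$. Then (3.3) has a solution with $\sum a_j^2=1$ and $b_j^2\le1$ such that*

$$
a_j(0)=0,\qquad b_j(0)^2=1-y_j^2/Y^2\qquad(m\le j\le n),
$$

*and, at time $\tau_*=\pi Y/4$,*

$$
\sum_{j=1}^n\frac{b_j(\tau_*)^2}{V_j}\le\frac{3Y}m. \tag{3.4}
$$

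*Proof.* Put $I_j=a_j^2$ and $S_j=\sum_{i\ge j}I_i$. Then $\dot S_j=2V_jb_ja_{j-1}a_j$. Thus

$$
M_j=b_j^2+S_j\qquad(0\le j\le n+1)
$$

is conserved, where $b_0=b_{n+1}=0$. Consider

$$
X=\sum_{j=1}^n\frac{S_j}{V_j}=\sum_{j=0}^ny_jI_j,\qquad \dot X=2\sum_{j=1}^nb_ja_{j-1}a_j .
$$

**The virial inequality.** Differentiating again and shifting indices gives

$$
\tfrac12\ddot X=\sum_{j=0}^nI_j(V_{j+1}b_{j+1}^2-V_jb_j^2)-\sum_{j=1}^nV_jI_{j-1}I_j-\sum_{j=1}^{n-1}\Delta_jb_jb_{j+1}a_{j-1}a_{j+1}.
$$

By admissibility,

$$
\Delta_j|b_ja_{j-1}||b_{j+1}a_{j+1}|\le\tfrac12\Delta_{j-1}b_j^2I_{j-1}+\tfrac12\Delta_{j+1}b_{j+1}^2I_{j+1}.
$$

So the last sum is at most $\frac12\sum_{j=0}^n\Delta_jI_j(b_j^2+b_{j+1}^2)$. With $\bar V_j=\frac12(V_j+V_{j+1})$, the middle sum is at most $\sum_{j=0}^n\bar V_jI_j^2$. Consequently

$$
\tfrac12\ddot X\ge\sum_{j=0}^n\bar V_jI_j(b_{j+1}^2-b_j^2-I_j)=\sum_{j=0}^n\bar V_jI_j(M_{j+1}-M_j). \tag{3.5}
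$$

**The data.** Take $a_j(0)=m^{-1/2}$ for $0\le j<m$, and $a_j(0)=0$ otherwise. Choose $b_j(0)\ge0$ so that

$$
M_j=1-y_j^2/Y^2 .
$$

This agrees with $M_0=1$ and $M_{n+1}=0$. It is possible because, for $1\le j<m$, it requires

$$
b_j(0)^2=\frac jm-\frac{y_j^2}{Y^2}\ge\frac{j-1}m .
$$

Comparison with $\int_0^1\sqrt x\,dx$ also gives

$$
\dot X(0)\ge\frac2m\sum_{i=0}^{m-2}\sqrt{i/m}\ge\frac43-\frac4m .
$$

**Conclusion.** Since $\bar V_j\le V_{j+1}$ and $V_{j+1}^{-1}\le y_1$,

$$
\bar V_j(M_j-M_{j+1})=\frac{\bar V_j}{V_{j+1}}\,\frac{y_j+y_{j+1}}{Y^2}\le\frac{2y_j+y_1}{Y^2}.
$$

By (3.5), the function $Z=X+y_1/2$ satisfies $\ddot Z+4Y^{-2}Z\ge0$. Variation of constants gives $Z(\tau_*)\ge\frac Y2\dot Z(0)$. Hence $X(\tau_*)\ge\frac23Y-\frac3mY$. On the other hand,

$$
X+\sum_{j=1}^n\frac{b_j^2}{V_j}=\sum_{j=1}^nM_j(y_j-y_{j-1})\le\int_0^Y\Big(1-\frac{y^2}{Y^2}\Big)dy=\frac23Y .
$$

This proves (3.4). ∎

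**Corollary 9.** *Consider an infinite chain whose coefficients $V_j$, with some choice of $V_0$, are admissible. Suppose that*

$$
V_j\asymp j^\beta,\qquad\omega(p_j)\asymp j^{-\alpha},\qquad 0\le\beta<1,\quad0<\alpha<\tfrac12 .
$$

*For $m\ge2$ and $n\ge n_0(m)$, the system (3.2) for the first $n$ triads has a solution with $\sum|z_\kappa|^2=1$ such that $z_{k_j}(0)=0$ for $j\ge m$ and, for some $\tau_*>0$,*

$$
\sum_{j>n/m}|z_{p_j}(0)|^2\ge1-Cm^{-1/2},\qquad\sum_{j>n/m}|z_{k_j}(\tau_*)|^2\ge1-Cm^{-1/2}. \tag{3.6}
$$

*The constant $C$ is independent of $m$ and $n$.*

*Proof.* We have $y_j\asymp j^{1-\beta}$, so Lemma 8 applies for large $n$. We also take $n\ge m^2$. For some fixed $c>0$, we have $b_j(0)^2\ge3/4$ when $m\le j\le cn$. Thus the conserved energy $\sum|z_\kappa|^2$ is $\gtrsim n^{1-\alpha}$.

Since $\sum a_j^2=1$ and $b_j^2\le1$, the modes $k_j,p_j$ with $j\le n/m$ carry, at any time, energy at most

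$$
2\omega(k_{\lfloor n/m\rfloor})\lesssim(n/m)^{1-\alpha}\le m^{-1/2}n^{1-\alpha}.
$$

At time $\tau_*$, Cauchy–Schwarz and (3.4) give

$$
\sum_j\omega(p_j)b_j^2\le\Big(\sum_j\frac{b_j^2}{V_j}\Big)^{1/2}\Big(\sum_jV_j\,\omega(p_j)^2\Big)^{1/2}\lesssim m^{-1/2}n^{1-\alpha}.
$$

Finally, normalize the energy using the symmetry $z(\tau)\mapsto cz(c\tau)$. ∎

## 4. Two chains

### 4.1. A collinear gravity–capillary chain

**Lemma 10.** *For $g=1$ there is an infinite chain on the positive $x_1$-axis with $k_j\asymp j^{1/2}$ and $p_j\asymp j^{-1/2}$ for $j\ge1$. Its finite initial segments are closed, and it satisfies the hypotheses of Corollary 9 with $\alpha=1/4$, $\beta=1/8$.*

*Proof.* For $k,p>0$, squaring twice shows that resonance is equivalent to

$$
9kp(k+p)^2=4(1+k^2)(1+p^2). \tag{4.1}
$$

There is no solution with $k,p\ge1$, and none with $k,p\le1/2$. The function $p(k+p)^2/(1+p^2)$ increases strictly on $(0,1]$. So for $k\ge1$ there is exactly one solution $p=P(k)$, and $P(k)<1$.

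With $x=k^2$ and $h=kp$, equation (4.1) reads

$$
9h(1+h/x)^2=4(1+1/x)(1+h^2/x).
$$

By the implicit function theorem, $h=kP(k)$ is analytic in $1/x$ near $0$, with value $4/9$ at $0$. Thus $P$ decreases strictly to $0$ on some interval $[k_*,\infty)$ with $k_*\ge1$.

Solutions of (4.1) with $k\le k_*$ have $p\ge c_*$ for some $c_*>0$. Choose $k_{-1}\ge k_*$ so large that $P(k_{-1})<\min(c_*,1/2)$. For $j\ge0$, define

$$
p_j=P(k_{j-1}),\qquad k_j=k_{j-1}+p_j .
$$

The triad with $j=0$ serves only to define $V_0$. In the variable $x$, one step is

$$
x\mapsto x_+=x+2h+h^2/x=x+\tfrac89+O(1/x).
$$

This gives the sizes of $k_j$ and $p_j$, and $\omega(p_j)\asymp j^{-1/4}$.

**Admissibility.** Here (3.1) reduces to $\gamma=\sqrt{kp}/(4\langle k+p\rangle)$. Thus $V(k,P(k))$ is $x^{1/8}$ times an analytic function of $1/x$ that is positive at $0$.

Write $\Delta f(x)=f(x_+)-f(x)$. Suppose $f$ is $x^\theta$ times an analytic function of $1/x$ with value $c$ at $0$. Then $\Delta f$ is $x^{\theta-1}$ times such a function with value $8\theta c/9$ at $0$. Applying this repeatedly, we find

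$$
\Delta V\sim c'x^{-7/8}\quad(c'>0),\qquad\Delta\log\Delta V\sim-\tfrac79x^{-1},\qquad\Delta^2\log\Delta V\sim\tfrac{56}{81}x^{-2}.
$$

For large $k_{-1}$, the sequence $V_j$ is therefore admissible, and $V_j\asymp j^{1/8}$.

**Closedness.** A resonant triad with two entries in $\mathcal K$ lies on the axis. Since $\omega$ increases with $|\xi|$, all three entries have the same sign. Write it as $(k,p,k+p)$ with $0<p\le k$. Then $p<1$ and $k>1/2$. So $p$ is not one of the $k_j$, and neither $k$ nor $k+p$ is one of the $p_j$.

If $p=p_j$, then $k>k_*$, and injectivity of $P$ gives $k=k_{j-1}$. Otherwise $k=k_i$ and $k+p=k_l$ with $i<l\le n$. Then $p=P(k_i)=p_{i+1}$. In both cases the triad belongs to the chain. ∎

### 4.2. A capillary chain

In this subsection $d=2$ and $g=0$, so $\omega(\xi)=|\xi|^{3/2}$. For $k\ne0$, let $\Gamma(k)$ be the set of $p$ such that $(k,p,k+p)$ is resonant and $\det(k,p)>0$. It is an analytic curve parametrized by $t=|p|\in(0,\infty)$, because resonance means

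$$
k\cdot p=\tfrac12\big((|k|^{3/2}+t^{3/2})^{4/3}-|k|^2-t^2\big)\in(0,|k|t).
$$

The direction of $p$ becomes orthogonal to $k$ both as $t\to0$ and as $t\to\infty$. Since $k\cdot p>0$, the curve is not contained in a line.

For $|k|=1$ and small $t$, we have $|q|=1+O(t^{3/2})$ and

$$
k\cdot p=\tfrac23t^{3/2}+O(t^2),\qquad q\cdot p=\tfrac23t^{3/2}+O(t^2),\qquad|q||k|-q\cdot k=\tfrac12t^2+O(t^3).
$$

Hence (3.1) gives

$$
8\gamma=(t^{1/2}+\tfrac23t)-(t^{1/2}-\tfrac23t)-\tfrac12t+O(t^{3/2})=\tfrac56t+O(t^{3/2}).
$$

By homogeneity,

$$
V(k,p)=\tfrac5{24}|p|^{7/4}|k|^{1/2}\big(1+O(|p|^{1/2}|k|^{-1/2})\big).
$$

Start from a large $k_0$. By the intermediate value theorem, we can choose successively $p_j\in\Gamma(k_{j-1})$ with $V_j=1$ and $|p_j|\asymp|k_{j-1}|^{-2/7}$. Then

$$
\omega(k_j)-\omega(k_{j-1})\asymp\omega(k_{j-1})^{-2/7}.
$$

It follows that $\omega(k_j)\asymp j^{7/9}$ and $\omega(p_j)\asymp j^{-2/9}$. This chain satisfies the hypotheses of Corollary 9 with $\alpha=2/9$, $\beta=0$.

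**Lemma 11.** *Every finite initial segment of this chain can be approximated arbitrarily closely by a closed chain with the following property. As $L\to\infty$, there are $k_j^L,p_j^L\in L^{-1}\mathbb Z^2$ converging to its carriers such that*

$$
k_j^L=k_{j-1}^L+p_j^L,\qquad\omega(k_j^L)-\omega(k^L_{j-1})-\omega(p_j^L)=O(L^{-3/2}). \tag{4.2}
$$

*Proof.* **Closing the chain.** Two nonzero vectors $\xi,a$ can be entries of one resonant triad only if

$$
|\xi+a|^6=(\omega(\xi)+\omega(a))^4\qquad\text{or}\qquad|\xi-a|^6=(\omega(\xi)-\omega(a))^4. \tag{4.3}
$$

The two identities cannot both hold. This follows from the parallelogram law and the inequality, valid for $x,y>0$,

$$
(x+y)^{4/3}+|x-y|^{4/3}\le2(x^2+y^2)^{2/3}<2(x^{4/3}+y^{4/3}).
$$

So a pair belongs to at most one triad. Moreover, no triad has two equal entries.

We construct the perturbed chain inductively. Suppose that it is closed so far and that its last vector $k=k_{j-1}$ is parallel to no other carrier. Let $p$ run over $\Gamma(k)$, let $\xi$ be $p$ or $k+p$, and let $a\ne k$ be an existing carrier.

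As $|p|\to\infty$, the direction of $\xi$ becomes orthogonal to $k$, and hence not orthogonal to $a$. Thus $|\omega(\xi\pm a)-\omega(\xi)|\to\infty$. So neither analytic identity (4.3) holds identically on $\Gamma(k)$. Neither does $\det(k+p,a)=0$, as one sees by letting $p\to0$.

Outside a discrete subset of $\Gamma(k)$, the extended chain is therefore closed and its last vector is parallel to no other carrier. Since $\Gamma(k)$ is analytic and not a line, its points with nonzero curvature and rational tangent direction are dense. Choose $p_j$ to be such a point outside the discrete set. The curve $\Gamma(k)$ depends continuously on $k$, so the resulting chain can be as close to the given one as we wish.

**Lattice points.** We use the argument of Bambah and Chowla [4]. Choose any $k_0^L\in L^{-1}\mathbb Z^2$ with $k_0^L\to k_0$, and suppose $k^L_{j-1}\to k_{j-1}$ has been constructed. Take a basis $e,f$ of $\mathbb Z^2$ with $e$ tangent to $\Gamma(k_{j-1})$ at $p_j$.

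Near $p_j$, the curve $\Gamma(k_{j-1}^L)$ is a graph $\{xe+h_L(x)f\}$. The functions $h_L$ converge in $C^2$ to a function with a nondegenerate critical point $x_0$, which corresponds to $p_j$. So $h_L$ has a critical point $x_L\to x_0$.

Let $x$ run through $L^{-1}\mathbb Z\cap[x_L,x_L+CL^{-1/2}]$, with $C$ large. Then $h_L(x)$ varies by more than $1/L$, in steps of size $O(L^{-3/2})$. One of its values is therefore within $O(L^{-3/2})$ of $L^{-1}\mathbb Z$. This gives a lattice point $p_j^L\to p_j$ within $O(L^{-3/2})$ of $\Gamma(k_{j-1}^L)$, and (4.2) follows. ∎

## 5. From chains to water waves

Fix a closed chain and a time $\tau_*>0$. From now on, constants may depend on both. We treat two cases together.

- **Euclidean case.** The chain is from Lemma 10, and we work on $\mathbb R^d$ with $g=1$.
- **Periodic case.** The chain is from Lemma 11, and we work on $\mathbb T^2_L$ with gravity $g/L^2$, for large $L$.

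Let $v=\sum_{\kappa\in\mathcal K}v_\kappa$, where $\hat v_\kappa$ is supported in the ball $B(\kappa,r_0)$ and $r_0$ is small and fixed. In the periodic case, each $v_\kappa$ is a single Fourier mode.

The quadratic term $-i\Omega F_2(v,v)$ is a sum of terms $Q_\pi(v,v)$, indexed by pairs $\pi=((\kappa,\iota),(\kappa',\iota'))$. The term $Q_\pi$ acts on $v_\kappa^\iota$ and $v_{\kappa'}^{\iota'}$ with symbol $-i\omega(\xi+\xi')\mu_2^{\iota\iota'}(\xi,\xi')$. Its phase is

$$
\Phi_\pi(\xi,\xi')=\omega(\xi+\xi')-\iota\omega(\xi)-\iota'\omega(\xi').
$$

Evaluate the phase at $(\iota\kappa,\iota'\kappa')$, using the limiting dispersion relation $|\xi|^{3/2}$ in the periodic case. Since the chain is closed, it vanishes only for:

- *chain pairs*, which correspond to the combinations $k_{j-1}+p_j$, $k_j-p_j$ and $k_j-k_{j-1}$;
- *mean pairs*, for which $\kappa=\kappa'$ and $\iota=-\iota'$.

Let $Q_\kappa$ be the sum of $Q_\pi$ over chain pairs with output carrier $\kappa$.

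**Lemma 12.** *Fix $\theta>0$ and a Sobolev index $s$. Let $T=\tau_*/\delta$ and $0<\sigma\le\delta^\theta$. Suppose that, on $[0,T]$,*

$$
\|v_\kappa\|_A\lesssim\delta,\qquad\|v_\kappa\|\lesssim\sigma,\qquad\|(\partial_t+i\Omega)v_\kappa-Q_\kappa(v,v)\|\lesssim\delta^2\sigma .
$$

*For small $\delta$, there is a solution $u\in C([0,T];H^s)$ with $u(0)=v(0)$ and*

$$
\|u-v\|\lesssim\delta\sigma,\qquad\|u\|_{A'}+\|u_t\|_A\lesssim\delta .
$$

*Proof.* For each pair $\pi$ that is not a chain pair, let $\mathcal B_\pi$ be the bilinear operator with symbol

$$
-\omega(\xi+\xi')\mu_2^{\iota\iota'}(\xi,\xi')/\Phi_\pi(\xi,\xi').
$$

These symbols are bounded on the relevant supports if $r_0$ is small. Indeed, except for mean pairs, $|\Phi_\pi|$ is bounded below. For mean pairs in the Euclidean case,

$$
|\omega(\xi)-\omega(\xi')|\le C|\xi+\xi'|\le\tfrac12|\xi+\xi'|^{1/2}\le\tfrac12\omega(\xi+\xi').
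$$

For mean pairs in the periodic case, $Q_\pi=0$ because $\omega(0)=0$, and we put $\mathcal B_\pi=0$.

Set $\mathcal B=\sum\mathcal B_\pi$, $U=v+\mathcal B(v,v)$ and $\mathcal N=(\partial_t+i\Omega)v$. Then $\|\mathcal N\|\lesssim\delta\sigma$. By the choice of $\mathcal B$,

$$
\operatorname{Res}U=\Big(\mathcal N-\sum_\kappa Q_\kappa(v,v)\Big)+\mathcal B(\mathcal N,v)+\mathcal B(v,\mathcal N)+i\Omega\big(F(U)-F_2(v,v)\big).
$$

The functions $v$, $\mathcal N$ and $U$ have Fourier support in a fixed ball. So (2.1) and Young's inequality give

$$
\|\operatorname{Res}U\|\lesssim\delta^2\sigma,\quad\|U-v\|\lesssim\delta\sigma,\quad\|U\|_{H^s}\lesssim_s\sigma,\quad\|U\|_{A'}+\|U_t\|_A\lesssim\delta .
$$

Apply Proposition 7 with an index $s'>\max(s,3/\theta)$ and with $\nu=C\delta$, $B=C\sigma$, $\rho=C\delta\sigma$. We have $\nu T\lesssim1$ and

$$
\rho^{1-3/s'}B^{3/s'}\lesssim\delta^{1+\theta-3/s'}=o(\delta).
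$$

Thus (2.3) holds for small $\delta$. ∎

## 6. Proof of Theorem 1

**Step 1: the orbit.** Use the chain of Lemma 10. Choose $C_1$ such that $k_j>2\Lambda$ and $p_j<1/(2\Lambda)$ whenever $j>C_1\Lambda^2$. Take $m$ large, depending only on $\varepsilon$, and let $n=\lceil C_1m\Lambda^2\rceil$. For $\Lambda\ge C_\varepsilon$, Corollary 9 provides an orbit $z(\tau)$, $0\le\tau\le\tau_*$.

The carriers present at $\tau=0$ lie between $p_n\gtrsim m^{-1/2}\Lambda^{-1}$ and $k_m\lesssim m^{1/2}$. Take $r_0<p_n/2$ small enough for Section 5, with the balls $B(\kappa,r_0)$ disjoint.

Choose a nonzero $\varphi\in C_c^\infty(\mathbb R^d)$ with $0\le\varphi\le1$ and $\int_{\{\varphi<1\}}\varphi^2\le m^{-1/2}\int\varphi^2$. For each $y\in\mathbb R^d$,

$$
Z^0(\tau,y)=\varphi(y)\,z(\varphi(y)\tau)
$$

solves (3.2), and $\sum_\kappa|Z^0_\kappa|^2=\varphi^2$.

**Step 2: one wave packet.** Let

$$
J_\delta=\delta^{7/4}\quad(d=1),\qquad J_\delta=\operatorname{diag}(\delta^{9/8},\delta^{5/8})\quad(d=2).
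$$

Let $\chi$ be the indicator function of $B(0,r_0)$. We solve

$$
(\partial_t+i\Omega)v_\kappa=\chi(D-\kappa)Q_\kappa(v,v) \tag{6.1}
$$

in the form

$$
v_\kappa(t,x)=\delta\,e^{i(\kappa\cdot x-\omega(\kappa)t)}Z^\delta_\kappa(\delta t,J_\delta x).
$$

The data are $Z_\kappa^\delta(0)=z_\kappa(0)\chi_0(J_\delta D)\varphi$, where $\chi_0\in C_c^\infty(B(0,r_0))$ and $\chi_0(0)=1$. Since $\det J_\delta=\delta^{7/4}$,

$$
\|v_\kappa\|=\delta^{1/8}\|Z_\kappa^\delta\|,\qquad\|v_\kappa\|_A=\delta\|Z_\kappa^\delta\|_A\lesssim\delta\|Z^\delta_\kappa\|_{H^2}.
$$

Equation (6.1) becomes

$$
\partial_\tau Z^\delta=-i\Theta_\delta(D)Z^\delta+N_\delta(Z^\delta,Z^\delta),\qquad\Theta_{\delta,\kappa}(\zeta)=\frac{\omega(\kappa+J_\delta\zeta)-\omega(\kappa)}\delta .
$$

For fixed $\zeta$, we have $\Theta_{\delta,\kappa}(\zeta)\to0$. This is clear for $d=1$. For $d=2$, collinearity gives $\partial_2\omega(\kappa)=0$, so

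$$
\Theta_{\delta,\kappa}(\zeta)=O(\delta^{1/8}|\zeta_1|+\delta^{1/4}|\zeta|^2).
$$

Hence the unitary operators $e^{-i\tau\Theta_\delta(D)}$ converge strongly to the identity on $H^2$, uniformly for $|\tau|\le\tau_*$.

We include the cutoffs $\chi(J_\delta D)$ in both inputs and the output of $N_\delta$. Its symbols are then uniformly bounded. They converge pointwise to the coefficients of the quadratic map $N_0$ in (3.2). By Young's inequality, $N_\delta:H^2\times H^2\to H^2$ is uniformly bounded. By dominated convergence, $N_\delta\to N_0$ strongly, and therefore uniformly on compact sets.

It follows that $Z^0$ satisfies the Duhamel equation for $Z^\delta$ up to an error $o(1)$ in $C([0,\tau_*];H^2)$. By Gronwall's inequality, $Z^\delta$ exists on $[0,\tau_*]$ for small $\delta$, and

$$
Z^\delta\to Z^0\quad\text{in }C([0,\tau_*];H^2). \tag{6.2}
$$

The part of $Q_\kappa(v,v)$ removed by the cutoff in (6.1) corresponds to $|\zeta|\ge r_0\delta^{-5/8}$. By the $H^2$ bound, its $L^2$ norm is $O(\delta^{9/8}\delta^{5/4})$, which is $O(\delta^2\delta^{1/8})$.

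Lemma 12 therefore applies with $\sigma=\delta^{1/8}$. It gives a solution $u^\delta$ on $[0,T]$, $T=\tau_*/\delta$, such that

$$
\|u^\delta(0)\|\sim\delta^{1/8}\|\varphi\|,\qquad\|u^\delta\|_{A'}+\|u_t^\delta\|_A\lesssim\delta .
$$

By (3.6), (6.2) and the choice of $\varphi$, for small $\delta$,

$$
\|P_{\ge1/\Lambda}u^\delta(0)\|^2+\|P_{\le\Lambda}u^\delta(T)\|^2\le C_2m^{-1/2}\|u^\delta(0)\|^2. \tag{6.3}
$$

The constant $C_2$ is independent of $m$ and $\Lambda$. We choose $m$ in Step 1 so that $C_2m^{-1/2}<\varepsilon^2/2$.

**Step 3: prescribing the energy.** The function $\delta\mapsto\|u^\delta(0)\|$ is continuous and positive for small $\delta$, and tends to $0$. So for every large integer $N$ we can choose a small $\delta$ with $N\|u^\delta(0)\|^2=E^2$. Then $N\delta\lesssim_E\delta^{3/4}\to0$ as $N\to\infty$. Fix a large $N$ and set

$$
U_\ell=\sum_{i=1}^Nu_i,\qquad u_i(t,x)=u^\delta(t,x-i\ell e_1).
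$$

We claim that $\operatorname{Res}U_\ell\to0$ in $L^1([0,T];L^2)$ as $\ell\to\infty$. Indeed,

$$
F(U_\ell)-\sum_iF(u_i)=\sum_{k\ge2}\ \sum_{i_1,\dots,i_k\text{ not all equal}}F_k(u_{i_1},\dots,u_{i_k}).
$$

In formula (2.1), each term carries an oscillating factor with phase $\ell\sum_l i_l\,\xi_l\cdot e_1$. This linear phase is not constant on $\{\xi_1+\dots+\xi_k=\xi\}$. By the Riemann–Lebesgue lemma, each term tends to $0$ for fixed $t$ and $\xi$.

The Fourier transform of the residual is dominated by

$$
\omega(\xi)\sum_{k\ge2}(CN)^k(\widetilde{u^\delta})^{*k}(\xi).
$$

This function is bounded in $L^2_\xi$, uniformly in $t$, because $N\delta$ is small. Dominated convergence proves the claim.

As $\ell\to\infty$, the translates become orthogonal, and so do their Fourier projections. In particular, $\|U_\ell(0)\|\to E$. Apply Proposition 7 with

$$
u_0=E\,U_\ell(0)/\|U_\ell(0)\|,\qquad \nu=CN\delta .
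$$

The numbers $\nu,B,T$ are fixed, while $\rho\to0$ as $\ell\to\infty$. So (2.3) holds for large $\ell$, and the resulting solution satisfies $\sup_t\|u-U_\ell\|\to0$.

Property (a) follows from Step 1, and (b) follows from (6.3). Property (c) follows from $\|u\|_{A'}\le2\nu$, conservation of $H$ and (2.2), provided $N$ was taken large enough. ∎

## 7. Proof of Theorem 3

Let $\mathcal S_M$ be the set in the statement. It is invariant under translations.

**Weak closedness.** Suppose $u_n(0)\in\mathcal S_M$ converges weakly in $H^r$ to $u_0\in H^s$. We show that $u_0\in\mathcal S_M$. Let $u_n$ be the corresponding solutions, bounded by $M$ in $H^r$. Then $\eta_n$ is bounded in $C^{5/2}$ and $\nabla\psi_n$ is bounded in $L^2\cap C^1$.

Flatten the fluid domains by vertical translation. The gradients of the velocity potentials are bounded in $L^2$ by the variational principle. By local Schauder estimates, they are bounded in $C^{1/2}$ up to the boundary. The classical Rellich inequality

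$$
\|G(\eta)\psi\|\le C(\|\nabla\eta\|_{L^\infty})\|\nabla\psi\|
$$

then shows that $G(\eta_n)\psi_n$ is bounded in $L^2\cap C^{1/2}$. By (1.1), $\partial_tu_n$ is bounded in $H^{-1}$.

Along a subsequence, therefore, $u_n(t)\rightharpoonup u(t)$ in $H^r$ for every $t\ge0$. The limit is bounded by $M$ in $H^r$ and is Lipschitz in $H^{-1}$, so it is continuous in $L^2$.

For each $t$, we have $\eta_n\to\eta$ in $C^2_{\rm loc}$ and $\nabla\psi_n\to\nabla\psi$ locally uniformly. Any locally uniform limit of the gradients of the potentials is the gradient of a finite-energy solution of the limiting Dirichlet problem. That gradient is unique. Hence $G(\eta_n)\psi_n\to G(\eta)\psi$ locally uniformly. By dominated convergence, $u$ solves (1.1). Thus $u_0\in\mathcal S_M$. In particular, $\mathcal S_M$ is closed in $H^s$.

**Empty interior.** Suppose that $\mathcal S_M$ contains a neighbourhood of some $f$. Theorem 1, used as in Corollary 2, gives a solution $w$ on an interval $[0,T]$ with

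$$
\|w(T)\|_{H^r}>M,\qquad\sup_t\|w(t)\|_A\le c_0/2,
$$

and with $w(0)$ so small that $f+w(0,\cdot-x_0)\in\mathcal S_M$ for every $x_0$. By translation invariance,

$$
f(\cdot+x_0)+w(0)\in\mathcal S_M .
$$

As $|x_0|\to\infty$, these data converge weakly to $w(0)$. So $w(0)$ has a global solution bounded by $M$ in $H^r$.

This solution is continuous in $A$, by interpolation. While its $A$ norm is at most $c_0$, its time derivative is bounded in $H^{r-3/2}\subset L^2\cap A$. Lemma 6 and a continuity argument show that it equals $w$ on $[0,T]$. This contradicts $\|w(T)\|_{H^r}>M$.

The last assertion of the theorem follows from Baire's theorem applied to $\bigcup_{M\in\mathbb N}\mathcal S_M$. ∎

## 8. Proof of Theorem 4

We may assume $\varepsilon<1/4$. Start with the infinite chain of Section 4.2, and choose $m$ large depending on $\varepsilon$. Put

$$
N_0=2\max\big(1,|k_m|,\sup_j|p_j|\big).
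$$

Choose $n$ so large that Corollary 9 applies and $|k_j|>2N_0/\varepsilon$ for $j>n/m$.

Replace the first $n$ triads by a nearby closed chain from Lemma 11. By continuous dependence for (3.2), the new system has an orbit with $\sum|z_\kappa|^2=1$ such that

$$
z_\kappa(0)=0\ \text{ if }|\kappa|\ge\tfrac34N_0,\qquad\sum_{|\kappa|\le3N_0/(2\varepsilon)}|z_\kappa(\tau_*)|^2<\varepsilon^2/2. \tag{8.1}
$$

Fix $r\in(1,3/2)$, and let

$$
\delta=cL^{-r},\qquad c=N_0^{-r}\varepsilon^{r/2}.
$$

Work on $\mathbb T_L^2$ with gravity $g/L^2$. Near the carriers, the dispersion relation is $\omega_L(\xi)=|\xi|^{3/2}+O(L^{-2})$. With the lattice points of Lemma 11, set

$$
v_\kappa(t,x)=\delta\,z^L_\kappa(\delta t)\,e^{i(\kappa^L\cdot x-\omega_L(\kappa^L)t)},\qquad z^L(0)=z(0).
$$

The equations $(\partial_t+i\Omega)v_\kappa=Q_\kappa(v,v)$ form a system of ordinary differential equations for $z^L$. It is (3.2), with coefficients evaluated at the points $\kappa^L$ and gravity $g/L^2$, and multiplied by factors $e^{\pm i\tau\Phi_j^L/\delta}$. Here, by (4.2),

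$$
\Phi_j^L=\omega_L(k_j^L)-\omega_L(k_{j-1}^L)-\omega_L(p_j^L)=O(L^{-3/2}).
$$

Since $r<3/2$, we have $\Phi_j^L/\delta\to0$. Thus $z^L\to z$ uniformly on $[0,\tau_*]$.

We have $\|v_\kappa\|_A\lesssim\delta$ and $\|v(0)\|=2\pi\delta L$. Since $r>1$, the number $\sigma=\delta L$ is at most $\delta^\theta$ for some $\theta>0$ and all large $L$. Lemma 12 gives a solution $u_L$ on $[0,\tau_*/\delta]$ with

$$
u_L(0)=v(0),\qquad\|u_L-v\|\lesssim\delta\|v(0)\|,\qquad\|u_L\|_{A'}\lesssim\delta .
$$

Now rescale:

$$
\eta(t,x)=L^{-1}\eta_L(L^{3/2}t,Lx),\qquad\psi(t,x)=L^{-1/2}\psi_L(L^{3/2}t,Lx).
$$

This is a solution of (1.1) on $\mathbb T^2$ with gravity $g$, and $u(t,x)=u_L(L^{3/2}t,Lx)$. It is defined up to time

$$
T=c^{-1}\tau_*L^{r-3/2}\longrightarrow0 .
$$

The functions $\eta,\nabla\eta,\nabla^2\eta,\nabla\psi$ are uniformly $O(\delta L)=o(1)$. With $N=N_0L$ and $L$ large, (8.1) gives statement (i).

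Finally, $\|u(0)\|=2\pi\delta$. Hence, with constants depending only on $r$,

$$
\|u(0)\|_{H^r}\lesssim\delta N^r=\varepsilon^{r/2},\qquad\|u(T)\|_{H^r}\gtrsim\delta(N/\varepsilon)^r=\varepsilon^{-r/2}.
$$

Taking $\varepsilon$ small and then $L$ large proves (ii). ∎
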